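\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\B{\mathscr{B}}
\def\D{\mathcal{D}}
\def\M{\mathscr{M}}
\def\d{\mathrm{d}}
\def\Cset{\mathbb{C}}
\def\Eset{\mathbb{E}}
\def\Rset{\mathbb{R}}
\def\Zset{\mathbb{Z}}

\begin{document}

\title[Uniqueness of the Toda lattice]
{Uniqueness of the Toda lattice among periodic chains with first integrals polynomial in the momenta}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We ask which periodic chains of $N\ge4$ identical particles with a nearest-neighbor potential $V$ are Liouville integrable with first integrals polynomial in the momenta. The degree of the integrals is arbitrary, and $V$ is not assumed to be close to an integrable potential. For a class of analytic potentials containing all meromorphic ones, we prove that the harmonic and Toda chains are the only such systems. If $V$ is not a polynomial, one additional integral already forces it to be a Toda potential. The Toda potential is singled out by a Melnikov integral, which appears as the commutator of the monodromies at the two ends of a heteroclinic orbit describing a two-particle collision. The results apply to Fermi-Pasta-Ulam-Tsingou, Morse, Lennard-Jones and rotor chains of every length $N\ge 4$.
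\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the integrability of periodic chains with Hamiltonians
\begin{equation}
H=\frac12\sum_{j=1}^Np_j^2+U(q),\quad
U(q)=\sum_{j=1}^NV(q_{j+1}-q_j),\quad q_{N+1}=q_1,
\label{eqn:H}
\end{equation}
where $V$ is real-analytic near $0$. A ring with nonzero mean spacing takes this form after a shift of the argument of $V$. We remove the motion of the center of mass, so that $q$ and $p$ lie in
\[
\Eset=\{q\in\Rset^N\mid q_1+\dots+q_N=0\}
\]
and the system has $N-1$ degrees of freedom.

Two integrable cases are classical. One is the \emph{harmonic} chain, in which $V$ is a polynomial of degree at most two. The other is given by the \emph{Toda potentials}
\begin{equation}
V(r)=\gamma e^{ar}+\gamma_1r+\gamma_0,\quad \gamma a\neq0,
\label{eqn:toda}
\end{equation}
whose first integrals were found by H\'enon \cite{H74} and Flaschka \cite{F74}. It is an old question whether there are others. In their recent work on the rigidity of the Toda lattice, Kaloshin, Koval and Tsodikovich \cite{KKT26} describe it as a Birkhoff conjecture for the Fermi-Pasta-Ulam model, and ask whether the Toda potential is the only integrable one, at least locally. We treat the global question for the following notion of integrability, which both classical cases satisfy.

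\begin{dfn}
\label{dfn:1a}
A \emph{polynomial first integral} of \eqref{eqn:H} is a first integral which is a polynomial in $p$ with coefficients analytic near $q=0$. Its \emph{leading part} is its homogeneous part of highest degree in $p$. It is \emph{additional} if it is functionally independent of $H$. The chain is \emph{polynomially integrable} if it has $N-1$ functionally independent polynomial first integrals in involution.
\end{dfn}

With this definition the question is the counterpart for chains of the polynomial Birkhoff conjecture for billiards, which was settled by Bialy and Mironov \cite{BM17} and Glutsyuk \cite{G21}.

Earlier results restrict either the integrals or the potential. Sawada and Kotera \cite{SK76} and Gutkin \cite{G85} characterized the exponential interaction by integrals of low degree or prescribed form. The symmetry approach \cite{Y06} does so on the infinite lattice, with local conservation laws. These arguments leave room for an integral of high degree which couples all particles of a ring. Integrals of arbitrary degree were treated by Kozlov and Treshchev \cite{KT90} when the potential is a finite sum of real exponentials. For polynomial $V$, nonintegrability was obtained by Ziglin's method in particular cases, such as the truncations of the three-particle Toda lattice \cite{Y88} and certain lattices with explicit symmetric solutions \cite{YU97}. To our knowledge, there is no earlier global classification which allows both a general potential and integrals of arbitrary degree.

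Our main theorem uses the following assumption.
\begin{enumerate}
\item[\bf(A)]
Either $V$ extends to an entire function, or there is $r_*\in\Cset\setminus\{0\}$ such that $V$ continues analytically along the segment
$\{\tau r_*\mid -1/(N-1)\le\tau<1\}$ and is unbounded on it.
\end{enumerate}
Every $V$ which extends meromorphically to $\Cset$ satisfies (A): if it has poles, take for $r_*$ one closest to $0$.

\begin{thm}
\label{thm:main}
Let $N\ge4$ and assume {\rm(A)}. The chain \eqref{eqn:H} is polynomially integrable if and only if it is harmonic or $V$ is a Toda potential. If $V$ is neither a polynomial nor a Toda potential, then there is no additional polynomial first integral at all.
\end{thm}

Assumption (A) can be exchanged for a condition on the integral, which holds for the integrals of H\'enon and Flaschka.

\begin{thm}
\label{thm:const}
Let $N\ge4$, and let $V$ be real-analytic near $0$ and not a polynomial. Suppose that \eqref{eqn:H} has a polynomial first integral whose leading part is independent of $q$ and is not a constant multiple of a power of $p\cdot p$. Then $V$ is a Toda potential.
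\end{thm}

\begin{rmk}\
\begin{enumerate}
\item[(i)]
Both theorems are false for $N=3$. See Section~$5.3$.
\item[(ii)]
We make no claim about first integrals which are not polynomial in the momenta. Potentials violating {\rm(A)}, such as $(1+r)^{5/2}$, are covered only by Theorem~$\ref{thm:const}$. For polynomial $V$ we exclude complete integrability, but not a single additional integral.
\end{enumerate}
\end{rmk}

The decisive step uses an idea of Yagasaki \cite{Y22}, who studied periodically forced planar systems near a heteroclinic orbit. He computed the monodromy matrices around the two equilibria at the ends of the orbit, and showed that they fail to commute when a Fourier coefficient of the Melnikov function is nonzero. Related uses of complex Melnikov integrals go back to Ziglin \cite{Z82b} and Morales-Ruiz \cite{M02}. In our setting the heteroclinic orbit is the collision of two particles joined by an exponential spring, and the forcing is exerted by the adjacent springs. The commutator is a quotient of gamma functions. Its zeros give the integrality condition of \cite{KT90}, now also for complex exponents, and the simplicity of these zeros excludes polynomial factors. Two preliminary steps reduce a general nonpolynomial $V$ to this situation. Polynomial potentials are handled by the Morales-Ramis theory.

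The rest of the paper is arranged as follows. Section~2 collects the basic facts on polynomial first integrals and homogeneous potentials. Section~3 carries out the reduction to a two-particle collision. The two theorems are proved in Section~4, and Section~5 contains examples.

\section{Fundamental Theories}

We complexify $\Eset$ and extend the inner product bilinearly. With $e_1,\dots,e_N$ the standard basis and indices taken modulo $N$, put
\[
\ell_j=e_{j+1}-e_j,\quad r_j=\ell_j\cdot q,\quad v_j=\ell_j\cdot p.
\]
Then $\ell_j\cdot\ell_j=2$ and $\ell_j\cdot\ell_{j\pm1}=-1$, and the other products vanish. The only linear relation among these vectors is $\sum_j\ell_j=0$. We assume $N\ge4$ until Section~5.3, so any three of them are linearly independent.

\subsection{Polynomial first integrals}

The facts in this subsection are standard in the theory of Killing tensors (cf.\ \cite{S94}). Let $\D=p\cdot\partial_q$. Let $F$ be a polynomial first integral of degree $d$, and let $F_n$ be its homogeneous part of degree $d-2n$ in $p$. Thus $F_0$ is the leading part, and $F_n=0$ if $n<0$ or $2n>d$. We have
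\begin{equation}
\D F_n=\nabla U\cdot\partial_pF_{n-1},\quad n\ge0.
\label{eqn:rec}
\end{equation}
The sum $\sum_nF_n$ is itself a first integral, and we replace $F$ by it when only one integral is under discussion. We call $F$ \emph{essential} if $F_0$ is not a constant multiple of a power of $p\cdot p$. If an additional integral exists, then subtracting a suitable polynomial in $H$ from it produces an essential one.

\begin{lem}
\label{lem:2a}
Let $G(q,p)$ be a homogeneous polynomial of degree $m$ in $p$ with analytic coefficients. The derivatives of order $m+1$ of its coefficients are fixed linear combinations of the derivatives of order $m$ of the coefficients of $\D G$.
\end{lem}

\begin{proof}
By Taylor expansion at an arbitrary point, it suffices to show that $\D$ is injective on polynomials of bidegree $(m+1,m)$ in $(q,p)$. The operators $\D$ and $q\cdot\partial_p$ generate an action of $\mathfrak{sl}_2$ on the polynomials of total degree $2m+1$. The space in question has weight $1$, and the lowering operator $\D$ is injective on it.
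\end{proof}

An \emph{exponential polynomial} is a finite sum $\sum_\alpha X_\alpha e^{\alpha\cdot q}$ with polynomials $X_\alpha$. The vectors $\alpha$ with $X_\alpha\ne0$ are its \emph{exponents}. Lemma~\ref{lem:2a} and induction in \eqref{eqn:rec} give the following.
\begin{enumerate}
\item[\bf(P1)]
If $\D G=0$, then $G$ is a polynomial in $q$. In particular, $F_0$ is one.
\item[\bf(P2)]
$F$ continues analytically along every path from $q=0$ along which $U$ does.
\item[\bf(P3)]
If $U$ is an exponential polynomial, then so is $F_n$, and each exponent of $F_n$ is a sum of at most $n$ nonzero exponents of $U$. If $U$ is a polynomial, then so is $F$.
\item[\bf(P4)]
Let $G^\nu$ be homogeneous of degree $m$ in $p$ and holomorphic for $q$ in a convex domain containing $0$. If $\D G^\nu\to0$ locally uniformly and the $m$-jets of $G^\nu$ at $q=0$ tend to zero, then $G^\nu\to0$ locally uniformly.
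\end{enumerate}
Looking at the terms of highest degree in $q$, we also obtain:
\begin{enumerate}
\item[\bf(P5)]
If $\alpha\neq0$, then $\D$ is injective on functions $Xe^{\alpha\cdot q}$ with $X$ a polynomial.
\end{enumerate}

Finally, let $\Omega$ be a skew-symmetric operator on $\Eset$. For $R=\sum_\kappa R_\kappa(q)p^\kappa$ put $R^\Omega=\sum_\kappa(\Omega\partial_q)^\kappa R_\kappa$. Since $\Omega\partial_q\cdot\partial_q=0$, we have
\begin{equation}
(Q\D G)^\Omega=0
\label{eqn:comp}
\end{equation}
for every $G$ polynomial in $p$ and every differential operator $Q$ in $q$ with constant coefficients.

\subsection{Morales-Ramis theory for homogeneous potentials}

We use two published results. Both are reviewed in \cite{MP09}.

\begin{lem}[Ziglin \cite{Z82a}]
\label{lem:2b}
Give the variables positive integer weights. If $f_1,\dots,f_n$ are functionally independent polynomials, then there are polynomials $P_1,\dots,P_n$ such that the parts of highest weight of $P_i(f_1,\dots,f_n)$, $i=1,\dots,n$, are functionally independent.
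\end{lem}

This is the usual statement on the lowest order terms of meromorphic germs, applied after each variable of weight $k$ is replaced by the $(-k)$th power of a new variable.

\begin{thm}[Morales-Ruiz and Ramis \cite{MR01}]
\label{thm:MR}
Let $W$ be a homogeneous polynomial of degree $k\ge3$ such that $\frac12p\cdot p+W(q)$ is Liouville integrable with meromorphic first integrals. Suppose that $\nabla W(\hat q)=\hat q\neq0$ and that the Hessian of $W$ at $\hat q$ is diagonalizable. Then each eigenvalue of this Hessian has, for some $j\in\Zset$, one of the forms
\[
j+\tfrac12kj(j-1),\qquad \tfrac{k-1}{2k}+\tfrac12kj(j+1),
\]
or one of the following:
\begin{align*}
k=3:\quad&-\tfrac1{24}+\tfrac16(1+3j)^2,\quad -\tfrac1{24}+\tfrac3{32}(1+4j)^2,\\
&-\tfrac1{24}+\tfrac3{50}(1+5j)^2,\quad -\tfrac1{24}+\tfrac3{50}(2+5j)^2;\\
k=4:\quad&-\tfrac18+\tfrac29(1+3j)^2;\\
k=5:\quad&-\tfrac9{40}+\tfrac5{18}(1+3j)^2,\quad -\tfrac9{40}+\tfrac1{10}(2+5j)^2.
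\end{align*}
\end{thm}

All these numbers are nonnegative. For even $k$, those in the interval $(0,k-1)$ are
\begin{equation}
\tfrac{k-1}{2k},\ 1\quad\text{if $k\ge6$};\qquad
\tfrac7{72},\ \tfrac38,\ \tfrac{55}{72},\ 1\quad\text{if $k=4$}.
\label{eqn:tab}
\end{equation}

\section{Preliminaries}

Throughout this section $V$ is not a polynomial and $F$ is an essential first integral. To single out the first spring we write
\[
q=\tfrac12x\ell_1+y,\quad p=\tfrac12v\ell_1+\eta,\quad y,\eta\in\ell_1^\perp,
\]
so that $x=r_1$ and $v=v_1$. The equations of motion are
\[
\dot x=v,\quad \dot v=-2\partial_xU,\quad \dot y=\eta,\quad \dot\eta=-\partial_yU.
\]

\subsection{The leading part}

At high energy a steep potential acts like a reflecting wall. We need a complex version of this familiar fact. Reflections in affine hyperplanes act on $p$ through their linear parts.

\begin{lem}
\label{lem:3a}
Let $z_\nu\to z$ in $\Cset$, $\omega\neq0$, $c,s_0>0$, and let $B$ be an open ball in $\ell_1^\perp$. Put $x_\nu(s)=z_\nu-s\omega$ and
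$S_\nu=\{(x_\nu(s),y)\mid 0\le s\le s_0,\ y\in B\}$.
Let $F^\nu$ be first integrals, of a fixed degree in $p$, for potentials $W_\nu(x)+\tilde U_\nu(x,y)$, where $F^\nu$, $W_\nu$ and $\tilde U_\nu$ are holomorphic near $S_\nu$. Assume the following as $\nu\to\infty$:
\begin{enumerate}
\item[(i)]
$W_\nu(z_\nu)=1$, $|W_\nu(x_\nu(s))|\le1-cs$, and $W_\nu(x_\nu(s))\to0$ for each $s\in(0,s_0]$;
\item[(ii)]
$\nabla\tilde U_\nu\to0$ uniformly on $S_\nu$;
\item[(iii)]
the coefficients of $F^\nu-K$ tend to zero uniformly on the face $s=s_0$ of $S_\nu$, where $K$ is a polynomial, homogeneous in $p$, with $\D K=0$.
\end{enumerate}
Then $K$ is invariant under the reflection in the hyperplane $r_1=z$.
\end{lem}

\begin{proof}
Fix $y_0$ near the center of $B$ and a small $\eta_0\in\ell_1^\perp$. Consider the solution with $(x,v,y,\eta)=(z_\nu,0,y_0,\eta_0)$ at $t=0$. By (i) we have $|\omega W_\nu'(z_\nu)|\ge c$, so $\dot v(0)\neq0$ for large $\nu$. Hence $x(t)-z_\nu$ has a double zero at $t=0$, and two arcs issuing from $t=0$ in opposite directions are mapped to the segment $x=x_\nu(s)$. Along both of them
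\[
\frac{v^2}4=1-W_\nu(x)-\int_{z_\nu}^x\partial_x\tilde U_\nu\,\d x,\quad
\frac{\d y}{\d x}=\frac\eta v,\quad
\frac{\d\eta}{\d x}=-\frac{\partial_y\tilde U_\nu}v.
\]
As long as $y\in B$, conditions (i) and (ii) give $\operatorname{Re}v^2\ge2cs$ for large $\nu$. Thus $1/|v|$ is bounded by the integrable function $(2cs)^{-1/2}$. It follows that $\eta\to\eta_0$ uniformly, that $y$ stays well inside $B$ if $\eta_0$ is small enough, and that both arcs extend to $s=s_0$.

The real part of $v$ is positive on one arc and negative on the other, so $v\to\pm2$ for each $s>0$. By dominated convergence the two end points tend to
\[
(q,p)=\bigl(q_0\mp\tfrac12s_0\omega p_\pm,\ p_\pm\bigr),\quad
q_0=\tfrac12z\ell_1+y_0,\quad p_\pm=\pm\ell_1+\eta_0.
\]
The function $F^\nu$ has the same value at both end points. By (iii) and $\D K=0$ we get $K(q_0,p_+)=K(q_0,p_-)$. Since $K$ is a polynomial and is homogeneous in $p$, the value $K(q,p)$ is unchanged by reflecting $p$ whenever $r_1=z$. Finally, $K$ is constant along free motions, and a generic free motion meets this hyperplane.
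\end{proof}

\begin{lem}
\label{lem:3b}
Under assumption {\rm(A)}, the leading part $F_0$ is independent of $q$ and symmetric in $p_1,\dots,p_N$.
\end{lem}

\begin{proof}
We begin with an observation. Suppose that a polynomial $K(q,p)$ is invariant under the reflections in all $N$ hyperplanes $r_j=z$, where $z\ne0$. Fix $j$. The other $N-1$ hyperplanes meet in a point, at which $r_j=-(N-1)z$. Their reflections generate all permutations of the coordinates centered at this point, and so they generate the reflection in $r_j=-(N-1)z$. Composing it with the reflection in $r_j=z$ gives a nontrivial translation along $\ell_j$. Hence $K$ is independent of $q$, and then it is symmetric in $p$.

For $\rho_\nu,E_\nu\neq0$ and an integer $m$, \eqref{eqn:rec} shows that
\begin{equation}
F^\nu=\sum_nF_n^\nu,\quad F_n^\nu=\rho_\nu^{-m}E_\nu^{-n}F_n(\rho_\nu q,p),
\label{eqn:Fnu}
\end{equation}
is a first integral for the potential $U(\rho_\nu q)/E_\nu$. We write this potential as $W_\nu(x)+\tilde U_\nu$ with $W_\nu(x)=V(\rho_\nu x)/E_\nu$.

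Suppose first that the second alternative of (A) holds. Let $\tau_\nu$ maximize $e^{-\tau}|V(\tau r_*)|$ on $[0,1-1/\nu]$. Then $\tau_\nu\to1$ and $E_\nu:=V(\tau_\nu r_*)\to\infty$. Take $\rho_\nu=1$, $z_\nu=\tau_\nu r_*$ and $\omega=r_*$. We have $|W_\nu(x_\nu(s))|\le e^{-s}\le1-s/2$ for $0\le s\le\tau_\nu$, and (i) of Lemma~\ref{lem:3a} follows. Let $q_*$ be the point with $r_1=r_*$ and $r_j=-r_*/(N-1)$ for $j\ne1$. Take $s_0$ small, and take for $B$ a small ball centered at the $y$-component of $q_*$. On $S_\nu$ the $r_j$ with $j\neq 1$ stay near $-r_*/(N-1)$, which gives (ii). By (P2) we can continue $F$ along the path $\tau q_*$ to the convex sets $S_\nu$, and (iii) holds with $K=F_0$. Hence $F_0$ is invariant under the reflection in $r_1=r_*$. The same argument applies to every spring, and the observation completes this case.

Suppose next that $V$ is entire, and put $\|V\|_R=\max_{|r|=R}|V(r)|$. By the three circles theorem $\log\|V\|_R$ is convex in $\log R$. Its slope tends to infinity because $V$ is transcendental. Thus $\|V\|_R$ grows faster than any power of $R$, and
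\[
\|V\|_{(1-s)R}\le(1-s)^{\kappa(R)}\|V\|_R\quad\text{for }0\le s\le\tfrac12,\quad
\text{where }\kappa(R)\to\infty.
\]
Choose $\rho_\nu$ with $|\rho_\nu|=\nu$ and $|V(\rho_\nu)|=\|V\|_\nu$, and put $E_\nu=V(\rho_\nu)$. Then $W_\nu\to0$ locally uniformly in the unit disk. Conditions (i) and (ii) hold with $z_\nu=\omega=1$ and with $s_0$, $B$ chosen as above for $r_*=1$.

Let $m$ be the degree of $F_0$ in $q$, and let $K$ be its part of degree $m$. Then $\D K=0$ and $F_0^\nu\to K$. For $n\ge1$ the derivatives of $F_n^\nu$ at $q=0$ tend to zero, because $|E_\nu|$ grows faster than any power of $\nu$. By \eqref{eqn:rec}, (P4) and induction, $F_n^\nu\to0$ locally uniformly on the convex domain $\max_j|r_j|<1$. This gives (iii). As before, $K$ is invariant under the reflections in all hyperplanes $r_j=1$. Hence $m=0$, and $F_0=K$ is symmetric.
\end{proof}

\subsection{Reduction to exponential polynomials}

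The next lemma is a local form of Poincar\'e's argument on resonances, carried out to second order in $V$. It does not use (A).

\begin{lem}
\label{lem:3c}
If $F_0$ is independent of $q$, then $V$ is an exponential polynomial.
\end{lem}

\begin{proof}
Write $\partial_{\ell_j}=\ell_j\cdot\partial_p$. By \eqref{eqn:rec},
\[
\D F_1=\sum_jV'(r_j)\,\partial_{\ell_j}F_0.
\]
For each $j\neq1$ choose $\xi$ with $\ell_j\cdot\xi=0\ne\ell_1\cdot\xi$, and let $Q$ be the product of the $N-1$ operators $\xi\cdot\partial_q$. Then \eqref{eqn:comp} gives
\[
(\partial_{\ell_1}F_0)(\Omega\ell_1)\,V^{(d+N-1)}(r_1)=0.
\]
The vectors $\Omega\ell_1$ fill $\ell_1^\perp$, and $V$ is not a polynomial. So $\partial_{\ell_1}F_0$ is divisible by $v_1$. In the same way, $\partial_{\ell_j}F_0=v_jG_j$ with polynomials $G_j(p)$ for all $j$. Therefore $F_1=\sum_jV(r_j)G_j+K$ with $\D K=0$, and $K$ is a polynomial by (P1). The next equation in \eqref{eqn:rec} is
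\begin{equation}
\D F_2=\sum_{i,j}V'(r_i)V(r_j)\,\partial_{\ell_i}G_j+\sum_iV'(r_i)\,\partial_{\ell_i}K.
\label{eqn:F2}
\end{equation}

Any three of the $\ell_j$ are independent. So for each pair of distinct indices $\{i,j\}\ne\{1,2\}$ there is $\xi$ with $\ell_i\cdot\xi=\ell_j\cdot\xi=0$ and $(\ell_1\cdot\xi,\ell_2\cdot\xi)\neq(0,0)$. Now let $Q$ be the product of high powers of these operators $\xi\cdot\partial_q$. It annihilates all terms on the right of \eqref{eqn:F2} except the two with $\{i,j\}=\{1,2\}$. On functions of $(r_1,r_2)$ it acts as a nonzero operator $\tilde Q(\partial_{r_1},\partial_{r_2})$. Hence \eqref{eqn:comp} gives
\[
(\tilde QP_\Omega)(\partial_{r_1},\partial_{r_2})\,V(r_1)V(r_2)=0,
\]
where
\[
P_\Omega(\lambda_1,\lambda_2)
=(\lambda_1\partial_{\ell_1}G_2+\lambda_2\partial_{\ell_2}G_1)\big|_{p=\Omega(\lambda_1\ell_1+\lambda_2\ell_2)}.
\]

Suppose that $V$ is not an exponential polynomial. Then its derivatives are linearly independent over $\Cset$, and so are the products $V^{(i)}(r_1)V^{(j)}(r_2)$. Thus $P_\Omega=0$ for all $\Omega$. A generic real $p$ is orthogonal to the nonzero vector $v_2\ell_1-v_1\ell_2$, so it equals $\Omega(v_2\ell_1-v_1\ell_2)$ for some $\Omega$. It follows that $v_2\partial_{\ell_1}G_2=v_1\partial_{\ell_2}G_1$. On the other hand,
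\[
-G_2+v_2\partial_{\ell_1}G_2=\partial_{\ell_1}\partial_{\ell_2}F_0=-G_1+v_1\partial_{\ell_2}G_1.
\]
Hence $G_1=G_2$, and likewise all $G_j$ coincide. Then $\partial_pF_0$ is parallel to $p$, so $F_0$ is a multiple of a power of $p\cdot p$. This is impossible, since $F$ is essential.
\end{proof}

\subsection{Reduction to a two-particle collision}

In this subsection we assume that
\begin{equation}
V=\sum_{b\in\B}V_b,\quad V_b(r)=c_b(r)e^{br},
\label{eqn:V}
\end{equation}
where $\B\subset\Cset$ is finite and the $c_b$ are nonzero polynomials. Let $a\ne0$ be an element of $\B$ of maximal modulus, and let $\gamma$ be the leading coefficient of $c_a$. We consider the Hamiltonian
\begin{equation}
H_0=\tfrac12p\cdot p+\gamma e^{ar_1},
\label{eqn:H0}
\end{equation}
which has the first integrals $h=\frac14v^2+\gamma e^{ax}$ and $\eta$. Since $V$ is entire, Lemma~\ref{lem:3b} shows that $F_0=f(\frac14v^2,\eta)$ for a polynomial $f$. Put
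\[
\Xi(h,\eta)=\partial_\eta f(h,\eta)-\partial_hf(h,\eta)\,\eta\in\ell_1^\perp.
\]

\begin{lem}
\label{lem:3d}
If $\xi$ is not a multiple of $\ell_1$, then the polynomial $\xi\cdot\Xi$ is not zero.
\end{lem}

\begin{proof}
We may assume $\xi\in\ell_1^\perp$. Since $\partial_{\ell_1}F_0=v\,\partial_hf$, we have
\[
v\,\xi\cdot\Xi(\tfrac14v^2,\eta)=\bigl((\ell_1\cdot p)\xi-(\xi\cdot p)\ell_1\bigr)\cdot\partial_pF_0.
\]
If this vanishes, then $F_0$ is annihilated by a nonzero infinitesimal rotation. As $F_0$ is symmetric, the infinitesimal rotations annihilating it form a subrepresentation of the symmetric group in $\Lambda^2\Eset$. This representation is irreducible \cite[Proposition~3.12]{FH91}. So $F_0$ is invariant under all rotations, and $F$ is not essential, a contradiction.
\end{proof}

Put $U_b=V_b(r_2)$ for $b\neq0$, and $U_0=\sum_jV_0(r_j)$.

\begin{lem}
\label{lem:3e}
Suppose that one of the following holds:
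\begin{enumerate}
\item[(i)] $b\in\B\setminus\{0,a\}$;
\item[(ii)] $b=a$ and $\B\subset\{0,a\}$;
\item[(iii)] $b=0$, $\B=\{0,a\}$ and $c_a$ is constant.
\end{enumerate}
Then there is an entire function $\Theta(q,p)$ such that
\begin{equation}
\frac{\d\Theta}{\d t}=\Xi(h,\eta)\cdot\nabla U_b
\label{eqn:Theta}
\end{equation}
along all solutions of the Hamiltonian system \eqref{eqn:H0}.
\end{lem}

\begin{proof}
The nonzero exponents of $U$ are the vectors $b'\ell_j$ with $b'\in\B\setminus\{0\}$. Let $b'\in\{0,b\}$, and suppose that $na\ell_1+b'\ell_2$ is a sum of at most $n+1$ of them. Let $n_j$ of the summands be multiples of $\ell_j$, with sum $s_ja\ell_j$. Then $|s_j|\le n_j$, and for some $s\in\Cset$
\[
s_1=n+s,\quad s_2=b'/a+s,\quad s_j=s\quad(j\ge3).
\]
If $s\neq0$ and $\kappa=\lceil|s|\rceil$, then
\[
n+1\ge\sum_jn_j\ge(n-\kappa)+n_2+(N-2)\kappa.
\]
This forces $N=4$, $\kappa=1$ and $(n_1,n_2,n_3,n_4)=(n-1,0,1,1)$. Then $s=-1$, $-a\in\B$ and $b'=a$, which is excluded in all three cases. Hence $s=0$, and we draw three conclusions.
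\begin{itemize}
\item The only way to write $na\ell_1$ with at most $n$ summands is with $n$ copies of $a\ell_1$.
\item In cases (i) and (ii), the only way to write $na\ell_1+b\ell_2$ with at most $n+1$ summands is with $n$ copies of $a\ell_1$ and one of $b\ell_2$.
\item In case (iii), the only way to write $na\ell_1$ with at most $n+1$ summands is with $n$ copies of $a\ell_1$.
\end{itemize}

Let $\Phi_n$ be the term of $F_n$ with exponent $na\ell_1$, and let $\Psi_n$ be the term of $F_{n+1}$ with exponent $na\ell_1+b\ell_2$. Put $\Psi_{-1}=0$. By (P3) and the above conclusions, \eqref{eqn:rec} yields $\Phi_0=F_0$ and, for $n\ge0$,
\begin{equation}
\D\Phi_{n+1}=V_a'(r_1)\,\partial_{\ell_1}\Phi_n,\quad
\D\Psi_n=V_a'(r_1)\,\partial_{\ell_1}\Psi_{n-1}+\nabla U_b\cdot\partial_p\Phi_n.
\label{eqn:PhiPsi}
\end{equation}

We next replace $c_a$ by $\gamma$. Nothing is needed in case (iii). In the other cases let $m=\deg c_a$, and choose $\xi$ with $\ell_1\cdot\xi=1$ and $\ell_2\cdot\xi=0$. The operator $\D$ commutes with translations. So (P5) and induction in \eqref{eqn:PhiPsi} show that $e^{-na\tau}\Phi_n(q+\tau\xi,p)$ and $e^{-na\tau}\Psi_n(q+\tau\xi,p)$ are polynomials in $\tau$ of degree at most $nm$. Replace $\Phi_n$ and $\Psi_n$ by the coefficients of $\tau^{nm}$ in these polynomials. They keep their exponents and satisfy \eqref{eqn:PhiPsi} with $V_a(r)=\gamma e^{ar}$.

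Now $\Phi=\sum_n\Phi_n$ and $\Psi=\sum_n\Psi_n$ are finite sums. Along the solutions of \eqref{eqn:H0}, $\Phi$ is constant and $\d\Psi/\d t=\nabla U_b\cdot\partial_p\Phi$. By (P5) the first recursion in \eqref{eqn:PhiPsi} determines $\Phi$ from $F_0$, so $\Phi=f(h,\eta)$. Hence $\partial_p\Phi=(\partial_hf)p+\Xi$, and $\Theta=\Psi-(\partial_hf)U_b$ satisfies \eqref{eqn:Theta}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:const}}

\subsection{Monodromy at the ends of the heteroclinic orbit}

In the variables $v$ and $u=\gamma e^{ax}$, the system \eqref{eqn:H0} gives $\dot v=-2au$ and $\dot u=avu$. For $\mu\neq0$ this planar system has the heteroclinic orbit
\[
v=-2\mu w,\quad u=\mu^2(1-w^2),\quad w=\tanh(a\mu t),\quad -1<w<1,
\]
which lies on the level $h=\mu^2$ and joins the equilibria $(v,u)=(\pm2\mu,0)$. We use $w$ as a coordinate on the complexified orbit, so that the equilibria are at $w=\mp1$. The corresponding solutions of \eqref{eqn:H0} are
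\[
x=x_0+\frac1a\log(1-w^2),\quad y=y_0+t\eta,\quad
t=\frac1{2a\mu}\log\frac{1+w}{1-w},
\]
where $\gamma e^{ax_0}=\mu^2$, and $y_0,\eta\in\ell_1^\perp$ are arbitrary. For the two adjacent springs, $j=2$ and $j=N$, we get
\begin{equation}
r_j=r_j^0+\frac1a\Bigl((\sigma_j-\tfrac12)\log(1+w)-(\sigma_j+\tfrac12)\log(1-w)\Bigr),\quad
\sigma_j=\frac{\ell_j\cdot\eta}{2\mu}.
\label{eqn:rj}
\end{equation}
Since $\ell_1,\ell_2,\ell_N$ are independent, the values $r_2^0$ and $r_N^0$ can be prescribed freely by the choice of $y_0$. For $j\neq1,2,N$, the function $r_j$ is affine in $t$.

Let $\Gamma_\pm$ be positively oriented loops based at $w=0$ which run along the real axis and encircle $w=\pm1$. Let $\Gamma$ be the commutator which traverses $\Gamma_+,\Gamma_-,\Gamma_+^{-1},\Gamma_-^{-1}$ in this order. The loops $\Gamma_\pm$ change $q$ and $t$ by translations and leave $p$ unchanged. So the solution and the time both return to their initial values along $\Gamma$. In the situation of Lemma~\ref{lem:3e} it follows that
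\begin{equation}
\sum_{j=1}^N(\ell_j\cdot\Xi)\oint_\Gamma V_0'(r_j)\,\d t=0\quad(b=0),\qquad
(\ell_2\cdot\Xi)\oint_\Gamma V_b'(r_2)\,\d t=0\quad(b\neq0),
\label{eqn:obs}
\end{equation}
where $\Xi=\Xi(\mu^2,\eta)$. For $j=2,N$ we define the entire function
\[
\M_j(b)=\oint_\Gamma e^{b(r_j-r_j^0)}\,\d t,\quad b\in\Cset.
\]

\begin{lem}
\label{lem:4a}
Let $\beta=b/a$, $\alpha_-=\beta(\sigma_j-\frac12)$ and $\alpha_+=-\beta(\sigma_j+\frac12)$. Then
\begin{equation}
\M_j(b)=-\frac{2\pi^2}{a\mu}\,
\frac{2^{-\beta}e^{-\pi i\beta}}{\mathsf{\Gamma}(1-\alpha_-)\,\mathsf{\Gamma}(1-\alpha_+)\,\mathsf{\Gamma}(-\beta)},
\label{eqn:Mel}
\end{equation}
where $\mathsf{\Gamma}$ is the gamma function. In particular, $\M_j(0)=0$ and $\M_j'(0)=2\pi^2/(a^2\mu)$.
\end{lem}

\begin{proof}
By \eqref{eqn:rj}, the form to be integrated is
\[
\theta=(a\mu)^{-1}(1+w)^{\alpha_--1}(1-w)^{\alpha_+-1}\d w.
\]
Its integral over $\Gamma$ is entire in $(\alpha_-,\alpha_+)$. We may therefore treat $\alpha_\pm$ as independent parameters with positive real parts. The Melnikov integral along the heteroclinic orbit then converges:
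\[
I=\int_{-1}^1\theta
=\frac{2^{\alpha_-+\alpha_+-1}}{a\mu}\,
\frac{\mathsf{\Gamma}(\alpha_-)\mathsf{\Gamma}(\alpha_+)}{\mathsf{\Gamma}(\alpha_-+\alpha_+)}.
\]
Let $\chi=\int_{-1}^w\theta$. The loop $\Gamma_-$ multiplies $\chi$ by $e^{2\pi i\alpha_-}$, and $\Gamma_+$ multiplies $\chi-I$ by $e^{2\pi i\alpha_+}$. Thus the monodromy matrices of the column vector $(\chi,1)$ at the two equilibria are
\[
M_-=\begin{pmatrix}e^{2\pi i\alpha_-}&0\\0&1\end{pmatrix},\quad
M_+=\begin{pmatrix}e^{2\pi i\alpha_+}&(1-e^{2\pi i\alpha_+})I\\0&1\end{pmatrix}.
\]
The commutator $M_+M_-M_+^{-1}M_-^{-1}$ adds to $\chi$ the constant
\[
\oint_\Gamma\theta=(1-e^{2\pi i\alpha_-})(1-e^{2\pi i\alpha_+})I,
\]
which is Pochhammer's formula. Now use $(1-e^{2\pi i\alpha})\mathsf{\Gamma}(\alpha)=-2\pi ie^{\pi i\alpha}/\mathsf{\Gamma}(1-\alpha)$, continue analytically in $\alpha_\pm$, and put $\alpha_-+\alpha_+=-\beta$.
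\end{proof}

For a polynomial $P$, Taylor's formula at $r_j^0$ gives
\begin{equation}
\oint_\Gamma P(r_j)e^{br_j}\,\d t
=e^{br_j^0}\sum_{l\ge0}\frac1{l!}P^{(l)}(r_j^0)\,\M_j^{(l)}(b),\quad j=2,N.
\label{eqn:Tay}
\end{equation}

\subsection{Nonpolynomial potentials}

\begin{prop}
\label{prop:4b}
If $V$ is an exponential polynomial but not a polynomial, and \eqref{eqn:H} has an essential first integral, then $V$ is a Toda potential.
\end{prop}

\begin{proof}
We use the notation of Section~3.3. Let $b\ne0$ satisfy (i) or (ii) of Lemma~\ref{lem:3e}. By Lemma~\ref{lem:3d} we can choose $\mu$ and $\eta$ such that $\ell_2\cdot\Xi\neq0$ and neither of $\alpha_\pm$ is an integer for $j=2$. We have $V_b'=Pe^{br}$, where $P=bc_b+c_b'$ has the same degree as $c_b$. By \eqref{eqn:obs}, the right side of \eqref{eqn:Tay} with $j=2$ vanishes for all $r_2^0$. The nonzero derivatives of $P$ are linearly independent, so $\M_2$ vanishes at $b$ to order at least $\deg c_b+1$.

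By \eqref{eqn:Mel}, $\M_2(b)=0$ only if $b/a$ is a nonnegative integer, and then the zero is simple. Since $0<|b|\le|a|$, we conclude that $b=a$ and that $c_b$ is constant. Thus case (i) cannot occur, which means that $\B\subset\{0,a\}$. Case (ii) then applies and shows that $c_a$ is constant.

It remains to show that the polynomial $V_0$, if present, has degree at most one. Suppose that its degree is $k\ge2$, and apply \eqref{eqn:obs} with $b=0$. The term $j=1$ vanishes because $\ell_1\cdot\Xi=0$. The terms with $j\neq1,2,N$ vanish because $V_0'(r_j)$ is a polynomial in $t$. For $j=2,N$, \eqref{eqn:Tay} and Lemma~\ref{lem:4a} give
\[
\oint_\Gamma V_0'(r_j)\,\d t=\frac{2\pi^2}{a^2\mu}V_0''(r_j^0)+(\text{terms of degree less than $k-2$ in }r_j^0).
\]
Recall that $r_2^0$ and $r_N^0$ are arbitrary. If $k\ge3$, we obtain $\ell_2\cdot\Xi=0$ for all $\mu\ne0$ and $\eta$. If $k=2$, we obtain $(\ell_2+\ell_N)\cdot\Xi=0$. Neither $\ell_2$ nor $\ell_2+\ell_N$ is a multiple of $\ell_1$, so both conclusions contradict Lemma~\ref{lem:3d}. Hence $V$ has the form \eqref{eqn:toda}.
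\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:const}$]
The given integral is essential. Apply Lemma~\ref{lem:3c} and then Proposition~\ref{prop:4b}.
\end{proof}

\subsection{Polynomial potentials}

\begin{prop}
\label{prop:4c}
If $V$ is a polynomial of degree $k\ge3$, then \eqref{eqn:H} is not polynomially integrable.
\end{prop}

\begin{proof}
Suppose that it is. By (P3) the integrals are polynomials in $(q,p)$. Give $q$ the weight $2$ and $p$ the weight $k$. The parts of highest weight of commuting polynomials commute. So Lemma~\ref{lem:2b} and a complex rescaling of $p$ show that Theorem~\ref{thm:MR} applies to $W=\frac1k\sum_jr_j^k$. In terms of $r_j=\ell_j\cdot\hat q$, the equation $\nabla W(\hat q)=\hat q$ reads
\begin{equation}
r_j=2r_j^{k-1}-r_{j-1}^{k-1}-r_{j+1}^{k-1},\quad j=1,\dots,N,
\label{eqn:dar}
\end{equation}
and every solution of \eqref{eqn:dar} comes from some $\hat q$. The Hessian at $\hat q$ is the quadratic form
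\begin{equation}
\xi\mapsto(k-1)\sum_jr_j^{k-2}(\ell_j\cdot\xi)^2.
\label{eqn:hess}
\end{equation}
We use only real solutions, so the Hessian is diagonalizable. There are three cases.

\emph{Case 1: $k$ is odd.} The maximum of $W$ on the real unit sphere is positive, and a positive multiple of a maximum point solves \eqref{eqn:dar}. By Theorem~\ref{thm:MR} the form \eqref{eqn:hess} is nonnegative. The numbers $\ell_j\cdot\xi$ are arbitrary with sum zero. Hence there are no distinct $i,j$ with $r_i<0$ and $r_j\le0$. Since $\sum_jr_j=0$, exactly one $r_i$ is negative, and it has the strictly largest modulus. As $k-1$ is even, the right side of \eqref{eqn:dar} for $j=i$ is positive. The left side is negative, a contradiction.

\emph{Case 2: $k$ and $N$ are even.} Take $r_j=(-1)^j4^{-1/(k-2)}$. The eigenvalues of \eqref{eqn:hess} are $(k-1)\sin^2(\pi l/N)$, $l=1,\dots,N-1$. For $l=N/2-1$ we get $(k-1)\cos^2(\pi/N)$. This lies in $(1,k-1)$, contrary to \eqref{eqn:tab}.

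\emph{Case 3: $k$ is even and $N$ is odd.} Let $J$ be the tridiagonal matrix of size $N-1$ with $2$ on the diagonal and $1$ next to it. Maximize $Y\cdot JY$ over the real vectors with $Y_j=Y_{N-j}$ and $\sum_j|Y_j|^{k/(k-1)}=1$. A maximizer may be taken nonnegative. After rescaling, it satisfies $JY=X$, where $X_j=Y_j^{1/(k-1)}$. If one entry vanished, so would its neighbors, and hence all entries. Thus all $X_j$ are positive, and
\[
r_N=0,\quad r_j=(-1)^jX_j\quad(1\le j\le N-1)
\]
solves \eqref{eqn:dar}. The equation for $j=N$ holds because $r_{N-1}=-r_1$.

The eigenvalues of \eqref{eqn:hess} are those of $J\operatorname{diag}(w_1,\dots,w_{N-1})$, where $w_j=(k-1)X_j^{k-2}$. This matrix is similar to a positive definite Jacobi matrix, so its eigenvalues are positive and simple. It has the positive eigenvector $X$ with eigenvalue $k-1$, which is the largest eigenvalue by the Perron-Frobenius theorem. So there are $N-2$ distinct eigenvalues in $(0,k-1)$. By \eqref{eqn:tab} this is possible only for $k=4$ and $N=5$.

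In that case the matrix acts on the vectors $(\xi_1,\xi_2,\pm\xi_2,\pm\xi_1)$ by
\[
\begin{pmatrix}2w_1&w_2\\w_1&3w_2\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}2w_1&w_2\\w_1&w_2\end{pmatrix},
\]
respectively. The first block has eigenvalues $3,\lambda_1$ and determinant $5w_1w_2$. The second has eigenvalues $\lambda_2,\lambda_3$ and determinant $w_1w_2$. Hence $3\lambda_1=5\lambda_2\lambda_3$ for distinct elements $\lambda_1,\lambda_2,\lambda_3$ of $\{\frac7{72},\frac38,\frac{55}{72},1\}$. The prime $5$ forces $\lambda_1=\frac{55}{72}$. Then the prime $11$ occurs only on the left side, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
The harmonic chain is polynomially integrable by its normal mode energies, and the Toda chain by \cite{H74,F74}. If $V$ is a polynomial and the chain is polynomially integrable, then it is harmonic by Proposition~\ref{prop:4c}. If $V$ is not a polynomial and there is an additional polynomial first integral, then there is an essential one. Its leading part is independent of $q$ by Lemma~\ref{lem:3b}, and Theorem~\ref{thm:const} shows that $V$ is a Toda potential.
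\end{proof}

\section{Examples}

\subsection{Fermi-Pasta-Ulam-Tsingou chains}

Consider
\begin{equation}
V(r)=\tfrac12r^2+\tfrac13\kappa_3r^3+\tfrac14\kappa_4r^4.
\label{eqn:ex1}
\end{equation}
Theorem~\ref{thm:main} gives the following.

\begin{prop}
For every $N\ge4$, the chain \eqref{eqn:H} with the potential \eqref{eqn:ex1} is polynomially integrable only if $\kappa_3=\kappa_4=0$.
\end{prop}

\begin{rmk}
There is no exception for $\kappa_4=\frac23\kappa_3^2$, where \eqref{eqn:ex1} agrees with a Toda potential to fourth order. More generally, no Taylor polynomial of degree at least three of a Toda potential gives a polynomially integrable chain.
\end{rmk}

\subsection{Molecular and rotor chains}

Let $r_0>0$, and consider the Morse, Lennard-Jones, rotor, logarithmic and finitely extensible potentials
\begin{equation}
\begin{split}
&(1-e^{-r})^2,\quad (r_0+r)^{-12}-(r_0+r)^{-6},\quad -\cos r,\\
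&-\log(r_0+r),\quad -\log(1-r^2).
\end{split}
\label{eqn:ex2}
\end{equation}
The first three are meromorphic on $\Cset$. The last two satisfy (A) with $r_*=-r_0$ and $r_*=1$, respectively.

\begin{prop}
For every $N\ge4$, the chains \eqref{eqn:H} with the potentials \eqref{eqn:ex2} have no additional polynomial first integral.
\end{prop}

\begin{rmk}
The Morse and rotor potentials are exponential polynomials, so they are excluded only at the monodromy step. For them $\beta=\frac12$ and $\beta=-1$, respectively, and \eqref{eqn:Mel} is nonzero for generic $\sigma_j$. For the rotor chain the Melnikov integral is $I=\pi/(a\mu\cos\pi\sigma_j)$. When $\sigma_j$ is imaginary, this is a hyperbolic secant of the kind familiar from the forced Duffing oscillator.
\end{rmk}

\subsection{Three particles}

Let $N=3$. Since $r_1+r_2+r_3=0$, we have
\[
r_1^4+r_2^4+r_3^4=\tfrac12(r_1^2+r_2^2+r_3^2)^2=\tfrac92(q\cdot q)^2.
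\]
So \eqref{eqn:ex1} with $\kappa_3=0$ gives a central force, and the angular momentum is an additional integral. Moreover, every two particles are neighbors. Hence $V(r)=\sin^{-2}(r+\pi/3)$ gives the three-particle Calogero-Sutherland system, which has a first integral with leading part $p_1^3+p_2^3+p_3^3$ \cite{M75}. Both potentials satisfy (A). Thus the condition $N\ge4$ cannot be removed from Theorem~\ref{thm:main} or Theorem~\ref{thm:const}.

\begin{thebibliography}{99}

\bibitem{BM17}
M.~Bialy and A.~E.~Mironov, Angular billiard and algebraic Birkhoff conjecture, \emph{Adv. Math.}, \textbf{313} (2017), 102--126.

\bibitem{F74}
H.~Flaschka, The Toda lattice. II. Existence of integrals, \emph{Phys. Rev. B}, \textbf{9} (1974), 1924--1925.

\bibitem{FH91}
W.~Fulton and J.~Harris, \emph{Representation Theory: A First Course}, Springer, New York, 1991.

\bibitem{G21}
A.~Glutsyuk, On polynomially integrable Birkhoff billiards on surfaces of constant curvature, \emph{J. Eur. Math. Soc.}, \textbf{23} (2021), 995--1049.

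\bibitem{G85}
E.~Gutkin, Integrable Hamiltonians with exponential potential, \emph{Physica D}, \textbf{16} (1985), 398--404.

\bibitem{H74}
M.~H\'enon, Integrals of the Toda lattice, \emph{Phys. Rev. B}, \textbf{9} (1974), 1921--1923.

\bibitem{KKT26}
V.~Kaloshin, I.~Koval and D.~Tsodikovich, Integrable nearest neighbor interaction Hamiltonians and the rigidity of the Toda lattice, arXiv:2611.34251.

\bibitem{KT90}
V.~V.~Kozlov and D.~V.~Treshchev, Polynomial integrals of Hamiltonian systems with exponential interaction, \emph{Math. USSR-Izv.}, \textbf{34} (1990), 555--574.

\bibitem{MP09}
A.~J.~Maciejewski and M.~Przybylska, Differential Galois theory and integrability, arXiv:0912.1046.

\bibitem{M02}
J.~J.~Morales-Ruiz, A note on a connection between the Poincar\'e-Arnold-Melnikov integral and the Picard-Vessiot theory, in \emph{Differential Galois Theory}, Banach Center Publ., \textbf{58} (2002), 165--175.

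\bibitem{MR01}
J.~J.~Morales-Ruiz and J.-P.~Ramis, A note on the non-integrability of some Hamiltonian systems with a homogeneous potential, \emph{Methods Appl. Anal.}, \textbf{8} (2001), 113--120.

\bibitem{M75}
J.~Moser, Three integrable Hamiltonian systems connected with isospectral deformations, \emph{Adv. Math.}, \textbf{16} (1975), 197--220.

\bibitem{SK76}
K.~Sawada and T.~Kotera, Toda lattice as an integrable system and the uniqueness of Toda's potential, \emph{Prog. Theor. Phys. Suppl.}, \textbf{59} (1976), 101--106.

\bibitem{S94}
V.~A.~Sharafutdinov, \emph{Integral Geometry of Tensor Fields}, VSP, Utrecht, 1994.

\bibitem{Y22}
K.~Yagasaki, Nonintegrability of time-periodic perturbations of single-degree-of-freedom Hamiltonian systems near homo- and heteroclinic orbits, arXiv:2205.04803.

\bibitem{Y06}
R.~Yamilov, Symmetries as integrability criteria for differential difference equations, \emph{J. Phys. A}, \textbf{39} (2006), R541--R623.

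\bibitem{Y88}
H.~Yoshida, Non-integrability of the truncated Toda lattice Hamiltonian at any order, \emph{Comm. Math. Phys.}, \textbf{116} (1988), 529--538.

\bibitem{YU97}
K.~Yoshimura and K.~Umeno, Nonintegrability of nonhomogeneous nonlinear lattices, \emph{J. Math. Phys.}, \textbf{38} (1997).

\bibitem{Z82a}
S.~L.~Ziglin, Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics. I, \emph{Funct. Anal. Appl.}, \textbf{16} (1982), 181--189.

\bibitem{Z82b}
S.~L.~Ziglin, Self-intersection of the complex separatrices and the nonexistence of the integrals in the Hamiltonian systems with one-and-half degrees of freedom, \emph{J. Appl. Math. Mech.}, \textbf{45} (1982), 411--413.

\end{thebibliography}

\end{document}
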